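\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}

\title{Small Sets in Ramanujan Complexes beyond the Spectral Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, in every dimension $n\geq 2$, the spectral bound $\sqrt q$ for the density of small subcomplexes of a Ramanujan complex can be improved by a power of $q$ whenever the order $q$ of the residue field is not a square. For square $q$ the bound can be attained. Over prime fields we lower the exponent from $1/2$ to $\min\{n/(4n-2),\,2/\sqrt n\}$, which tends to zero with the dimension. The main tool is an incidence estimate for families of complete flags.
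\end{abstract}

\section{Introduction}

Let $X$ be a finite $n$-dimensional simplicial complex, and write $X(i)$ for its set of $i$-dimensional faces. We call the elements of $X(n)$ chambers and those of $X(n-1)$ panels, and we suppose that each panel lies in $q+1$ chambers. For $Z\subseteq X(n-1)$ put
\[ e(Z) := |\{ \sigma\in X(n) : \text{every panel of } \sigma \text{ belongs to } Z\}|. \]
The small-set expansion problem is to determine how large $e(Z)/|Z|$ can be when $Z$ is a small fraction of all panels. Equivalently, one asks how few panels a small set of chambers can have. If $n=1$, then $X$ is a $(q+1)$-regular graph and $e(Z)$ is the number of edges inside the vertex set $Z$. Small sets in a random regular graph have average degree at most $2+\epsilon$. For Ramanujan graphs the best known bound on the average degree is Kahale's $\sqrt q+1+\epsilon$ \cite{Kahale}.

We study this problem for the Ramanujan complexes of Li \cite{Li} and of Lubotzky, Samuels and Vishne \cite{LSV1}, \cite{LSV2}. These are finite quotients of the building of $\PGL_{n+1}$ over a local field with residue field $\F_q$, and their definition is recalled in the next section. We call a set of faces of a given dimension \emph{small} if it contains at most a $q^{-C}$ fraction of all such faces, where $C=C(n)$ is a sufficiently large constant. For fixed $n$ and $q$, small sets may therefore have size linear in that of $X$. Constants implied by $\ll$ depend only on $n$ unless otherwise indicated.

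In every dimension, eigenvalue arguments give
\begin{equation}\label{eq:spectral}
e(Z)\ll q^{1/2}|Z|
\end{equation}
for small $Z$ (see Remark \ref{rem:spectral}). It was widely expected that the arithmetic constructions would expand better than their spectrum guarantees. Kamber and Kaufman \cite{KK} showed that this can fail. Using closed orbits of subgroups defined over subfields, they found arithmetic Ramanujan graphs for which Kahale's bounds are attained, and Ramanujan complexes with poor vertex expansion. This leaves the question of whether \eqref{eq:spectral} remains the truth when $\F_q$ has no subfield of order $\sqrt q$. To our knowledge no smaller exponent was known in any dimension. We answer the question for all $n\geq2$.

\begin{theorem}\label{thm:general}
There is an absolute constant $c>0$ such that the following holds for all $n\geq 2$.
\begin{enumerate}
\item[(i)] If $q$ is not a square, then every small set $Z$ of panels in an $n$-dimensional Ramanujan complex with residue field $\F_q$ satisfies $e(Z)\ll q^{1/2-c/n}|Z|$.
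\item[(ii)] If $q$ is a square and $n+1$ is prime, then there are arbitrarily large $n$-dimensional Ramanujan complexes $X$ with residue field $\F_q$, and non-empty sets $Z$ of panels, such that $|Z|\ll_{n,q}|X(0)|^{1/2}$ and $e(Z)\geq q^{1/2}|Z|/(n+1)$.
\end{enumerate}
\end{theorem}

Estimates for the number of faces spanned by small sets have recently become important in the explicit construction of expanders. Hsieh, Lin, Mohanty, O'Donnell and Zhang \cite{HLMOZ} bounded the triangle density of small sets in Ramanujan complexes in order to pass the spectral barrier for two-sided vertex expansion. Two-sided lossless expanders were then obtained from cubical complexes in \cite{HLMRZ}. In those works the complex is combined with a random-like graph of constant size. Our results concern the complexes themselves.

By part (ii), an improvement of \eqref{eq:spectral} has to use the arithmetic of $\F_q$. We use it in the links of vertices, which are the flag complexes of $\F_q^{n+1}$. The Ramanujan property forces a small subcomplex to meet some link in few points off a hyperplane, while incidence estimates force a dense subcomplex to meet every link in many. Over prime fields the resulting gain is large.

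\begin{theorem}\label{thm:prime}
Let $n\geq2$ and let $X$ be an $n$-dimensional Ramanujan complex whose residue field has prime order $p$. Then every small set $Z$ of panels satisfies
\[ e(Z)\ll p^{\theta_n}|Z|, \qquad \theta_n:=\min\Big\{\frac{n}{4n-2},\ \frac{2}{\sqrt n}\Big\}. \]
\end{theorem}

Thus $\theta_2=1/3$, $\theta_3=3/10$, and $\theta_n\to0$. In large dimension these complexes achieve, up to a factor $p^{\epsilon}$, the best conceivable bound $e(Z)\ll|Z|$. In dimension two we obtain the following statement about vertex sets.

\begin{corollary}\label{cor:triangles}
In a $2$-dimensional Ramanujan complex with residue field of prime order $p$, a small set $U$ of vertices spans $O(p^{4/3}|U|)$ triangles.
\end{corollary}

For square $q$, the examples in Theorem \ref{thm:general} have at least $q^{3/2}/3$ triangles per vertex. We do not know the optimal exponent in Theorem \ref{thm:prime} for any fixed $n$. Our method also says nothing about graphs, whose links carry no geometry, so the case $n=1$ remains open.

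The incidence problem behind Theorem \ref{thm:prime} is the following. Suppose that a family of complete flags in an $(n+1)$-dimensional space admits at least $r$ choices for any one subspace of any flag when the others are held fixed. How many points must occur? A subfield of order about $r$ gives an example with about $r^n$ points. In characteristic large compared with $r$ we prove the lower bounds $r^{2n-1}$ and $r^{n^{3/2}/4}$, up to constants. For $n=2$ the first is a case of the Szemer\'edi-Trotter theorem in positive characteristic, due to Lewko \cite{LewkoST} and to Miao and Xie \cite{MX}. Our proof builds on Lewko's interpolation with a slope variable, and on its three-dimensional development by Pham, Shen, Tran and Xue \cite{PSTX}. A different counting problem for real and complex flags was treated in \cite{KSSY}. For general $q$ we use a form of the Bourgain-Katz-Tao theorem \cite{BKT} proved in \cite{LewkoRes}, and we make no attempt to compute $c$.

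\section{The spectral method}

Let $F$ be a non-archimedean local field with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $\F_q$. The vertices of the building $\B$ of $\PGL_{n+1}(F)$ are the homothety classes $[L]$ of $\mathcal O$-lattices in $F^{n+1}$. The faces containing $[L]$ correspond to flags in the $\F_q$-vector space $\pi^{-1}L/L$, and the chambers among them to complete flags. We consider finite quotients $X=\Gamma\backslash\B$, where $\Gamma\leq\PGL_{n+1}(F)$ and every non-identity element of $\Gamma$ moves every vertex a distance at least $3$. Then $X$ is a simplicial complex and $\B\to X$ is an isomorphism on links. We regard functions on $X(0)$ as functions of lattices.

The Hecke operators
\[ A_kf(L)=\sum_{\substack{L\subseteq L'\subseteq\pi^{-1}L\\ [L':L]=q^k}}f(L'),\qquad 0\leq k\leq n+1, \]
are normal and commute, so $\ell^2(X(0))$ has an orthonormal basis of joint eigenfunctions. At most $n+1$ of these are \emph{trivial}: they come from characters of the vertex type, and have constant modulus. The complex is \emph{Ramanujan} if for each of the others there are $z_0,\ldots,z_n$ of modulus one such that, for every $k$, the eigenvalue of $A_k$ is $q^{k(n+1-k)/2}$ times the $k$-th elementary symmetric polynomial in the $z_i$. Infinite families exist for every $n$ and $q$ \cite{LSV1}, \cite{LSV2}.

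We use this property by counting paths which are determined by their endpoints. For graphs these are the non-backtracking walks, which were used to bound subgraph densities in \cite{AD} and \cite{HMMP}. For buildings they are the geodesic flows of Lubetzky, Lubotzky and Parzanchevski \cite{LLP}. From now on, one-dimensional subspaces of a vector space will be called points.

\begin{lemma}\label{lem:flow}
Let $X$ be Ramanujan and let $U\subseteq X(0)$ be non-empty. Suppose that for every lattice $L$ lying over $U$ and every hyperplane $H$ of $\pi^{-1}L/L$, there are at least $2q^{n/2}$ points $L'/L\not\subseteq H$ such that $L'$ lies over $U$. Then $|U|\geq q^{-C_0}|X(0)|$, where $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $T_jf(L)$ be the sum of $f(L')$ over all lattices $L'\supseteq L$ with $[L':L]=q^j$. The sum of $(-1)^kq^{k(k-1)/2}$ over the subspaces of a non-zero $\F_q$-vector space, $k$ being the dimension of the subspace, is zero. Applying this to $(L'\cap\pi^{-1}L)/L$ gives the classical identity
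\[ \Big(\sum_{k=0}^{n+1}(-1)^kq^{k(k-1)/2}A_ku^k\Big)\Big(\sum_{j\geq0}T_ju^j\Big)=1. \]
On a non-trivial eigenfunction the first factor acts by $\prod_i(1-q^{n/2}z_iu)$. The eigenvalue of $T_j$ on it therefore has modulus at most $\binom{j+n}{n}q^{jn/2}\leq(j+1)^nq^{jn/2}$. On a trivial eigenfunction the modulus is at most the number of terms in $T_j$, which is at most $(2q^n)^j$. Hence
\begin{equation}\label{eq:mixing}
\langle T_j1_U,1_U\rangle\leq (j+1)^nq^{jn/2}|U|+(n+1)(2q^n)^j\frac{|U|^2}{|X(0)|}.
\end{equation}

Now fix $L_0$ over $U$. Consider chains $L_0\subset L_1\subset\cdots\subset L_j$ of lattices over $U$, each of index $q$ in the next, such that $\pi L_{i+1}\not\subseteq L_{i-1}$ for $0<i<j$. This condition says that the point $L_{i+1}/L_i$ is off the hyperplane $\pi^{-1}L_{i-1}/L_i$. By hypothesis there are at least $(2q^{n/2})^j$ such chains.

Along such a chain, multiplication by $\pi$ maps $L_{i+1}/L_i$ isomorphically onto $L_i/L_{i-1}$. Thus $L_j/L_0$ is cyclic and $L_i=L_0+\pi^{j-i}L_j$, so distinct chains end in distinct lattices. It follows that
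\[ \langle T_j1_U,1_U\rangle\geq 2^jq^{jn/2}|U|. \]
Choose $j=j(n)$ with $2^j\geq2(j+1)^n$. Comparison with \eqref{eq:mixing} gives $|U|/|X(0)|\geq q^{-jn/2}/(2n+2)$.
\end{proof}

\section{The incidence estimate}

Let $\K$ be a field of characteristic $p$. For a finite set $Q\subset\K^{m}$, let $h_Q(D)$ be the dimension of the space of functions on $Q$ given by polynomials of degree at most $D$. Clearly $h_Q(D)\leq|Q|$. We bound $h_Q$ rather than $|Q|$ from below, because this stronger conclusion can be iterated.

We write points of $\K^{a+1}$ as $(t,y)$ with $t\in\K$ and $y\in\K^a$. All lines in this section have the form $\{(t,b+ts):t\in\K\}$, and $s\in\K^a$ is called the slope.

\begin{proposition}\label{prop:inc}
Let $a,D\geq1$ and $r,M\geq2$ be integers with $D\leq rM/4$ and $D,M<p$. Let $Q\subset\K^{a+1}$ be finite and non-empty, and let $\mathcal L$ be a set of lines, each containing at least $r$ points of $Q$. Suppose that for each $x\in Q$, no non-zero polynomial of degree at most $2M$ vanishes on the slopes of all the lines of $\mathcal L$ through $x$. Then
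\[ h_Q(D)\geq\frac{1}{2^aM}\binom{D+a+1}{a+1}. \]
\end{proposition}

The passage from lines to radial vanishing in the proof is taken from \cite{LewkoST}. Differentiation in the slope, and a Wronskian along each line, are used in \cite{PSTX}.

\begin{proof}
Let $\mathcal V$ be the space of polynomials $\Phi(t,y,s)$ of degree at most $D$ in $(t,y)$ and at most $M$ in $s$. Then
\[ \dim\mathcal V=\binom{D+a+1}{a+1}\binom{M+a}{a}. \]
Let $\mathcal V_0$ consist of those $\Phi\in\mathcal V$ for which $\Phi(t,b+ts,s)$ is the zero polynomial in $t$ for every line $(b,s)$ of $\mathcal L$. Expand
\[ \Phi(t+u,y+us,s)=\sum_{k}c_k(t,y,s)u^k. \]
Here $c_k$ has degree at most $D$ in $(t,y)$ and at most $M+k$ in $s$.

We first observe that $\Phi\in\mathcal V_0$ if and only if
\begin{equation}\label{eq:radial}
\Phi(t_0+u,y_0+us,s)\in u^M\K[u,s]\qquad\text{for all }(t_0,y_0)\in Q.
\end{equation}
Indeed, if $\Phi\in\mathcal V_0$ then $c_k(t_0,y_0,\cdot)$ vanishes at the slope of every line of $\mathcal L$ through $(t_0,y_0)$. For $k<M$ its degree is less than $2M$, so it is zero. Conversely, \eqref{eq:radial} gives the restriction of $\Phi$ to a line of $\mathcal L$ at least $rM>D$ zeros counted with multiplicity.

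Next we claim that $\mathcal V_0$ is stable under the operators $\partial_{y_i}$ and $\partial_{s_i}+t\partial_{y_i}$, both of which preserve $\mathcal V$. Let $\Phi\in\mathcal V_0$ and fix a line of $\mathcal L$. Let $G(t)$ and $H(t)$ be the restrictions to this line of $\partial_{y_i}\Phi$ and $(\partial_{s_i}+t\partial_{y_i})\Phi$. Both have degree at most $D$. Differentiating \eqref{eq:radial} in $s_i$ and putting $u=t-t_0$, we find that
\begin{equation}\label{eq:pencil}
(t-t_0)^M \text{ divides } H-t_0G
\end{equation}
for at least $r$ distinct values of $t_0$. For each of them the Wronskian
\[ H'G-HG'=(H-t_0G)'G-(H-t_0G)G' \]
is divisible by $(t-t_0)^{M-1}$. Its degree is less than $2D\leq r(M-1)$, so it vanishes.

Suppose that $G\neq0$. Then $H/G$ is a rational function of degree less than $p$ with zero derivative, so $H=\beta G$ for some $\beta\in\K$. By \eqref{eq:pencil}, $G$ vanishes to order $M$ at each of our values $t_0\neq\beta$. This is impossible because $(r-1)M>D$. Hence $G=0$, and then \eqref{eq:pencil} forces $H=0$. This proves the claim.

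It follows that $\mathcal V_0=0$. Otherwise, since $D<p$, repeated application of the $\partial_{y_i}$ would produce a non-zero element of $\mathcal V_0$ independent of $y$. On such polynomials $\partial_{s_i}+t\partial_{y_i}$ acts as $\partial_{s_i}$. Since $M<p$, we would arrive at a non-zero element of $\mathcal V_0$ depending on $t$ alone. No such polynomial vanishes identically on a line, and $\mathcal L$ is non-empty.

Finally we count the conditions in \eqref{eq:radial}. They state that for $k<M$ and $|\alpha|\leq2M$, the coefficient of $s^\alpha$ in $c_k$ vanishes on $Q$. This coefficient is a polynomial of degree at most $D$ in $(t,y)$, so each pair $(k,\alpha)$ imposes at most $h_Q(D)$ independent linear conditions on $\Phi$. Therefore
\[ \dim\mathcal V\leq M\binom{2M+a}{a}h_Q(D)\leq 2^aM\binom{M+a}{a}h_Q(D), \]
as required.
\end{proof}

\section{Reduction to thick families of flags}

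Let $V$ be a vector space of dimension $n+1$ over $\F_q$. Let $\Omega$ be a non-empty set of complete flags
\[ 0=V_0\subset V_1\subset\cdots\subset V_n\subset V_{n+1}=V. \]
We say that $\Omega$ is \emph{$r$-thick} if, for every flag in $\Omega$ and every $1\leq i\leq n$, at least $r$ flags of $\Omega$ (including the given one) agree with it except possibly at $V_i$. We write $P(\Omega)$ for the set of points $V_1$ which occur. Let $N_n(r)$ be the minimum of $|P(\Omega)|$ over all $r$-thick families in $\F_q^{n+1}$, with $N_n(r)=\infty$ if there are none.

Thickness passes to lower dimensions in two ways. The flags of $\Omega$ with a given $V_1=x$ form an $r$-thick family $\Omega_x$ in $V/x$. Those with a given $V_n$ form an $r$-thick family in $V_n$. We also need two simple facts.

\begin{lemma}\label{lem:affine}
Let $\Omega$ be $(r+1)$-thick with $r\geq1$, and let $H\subset V$ be a hyperplane. Then the flags of $\Omega$ with $V_1\not\subseteq H$ form an $r$-thick family.
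\end{lemma}

\begin{proof}
Choose a flag in $\Omega$ for which the largest $i$ with $V_i\subseteq H$ is as small as possible. If $i\geq1$ then $V_i=V_{i+1}\cap H$, and any other choice of $V_i$ lowers this index. So $i=0$ and the family is non-empty. If $V_1\not\subseteq H$, then only one point of $V_2$ lies in $H$, so at most one choice of $V_1$ is lost. The choices of the other subspaces are unaffected.
\end{proof}

\begin{lemma}\label{lem:base}
If $\Omega$ is $r$-thick, then no non-zero form of degree less than $r$, over any extension of $\F_q$, vanishes on $P(\Omega)$. In particular $N_n(r)\geq\binom{r-1+n}{n}\geq r^n/n!$.
\end{lemma}

\begin{proof}
Suppose that such a form vanishes identically on every $V_i$ occurring in $\Omega$. Each $V_{i+1}$ which occurs contains at least $r$ of these as hyperplanes, so the form vanishes identically on $V_{i+1}$. By induction it vanishes on $V$.
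\end{proof}

We can now reduce our problem to lower bounds for $N_n$.

\begin{lemma}\label{lem:reduction}
Suppose that $N_n(r)\geq2q^{n/2}$. Then $e(Z)\leq(r+1)|Z|$ for every small set $Z$ of panels in an $n$-dimensional Ramanujan complex with residue field $\F_q$.
\end{lemma}

\begin{proof}
Suppose that $e(Z)>(r+1)|Z|$, and start from the chambers counted by $e(Z)$. As long as some panel lies in between $1$ and $r$ of the remaining chambers, delete those chambers. At most $r|Z|$ chambers are deleted. We are left with a non-empty set $Y$ of chambers such that each of their panels lies in at least $r+1$ members of $Y$.

Let $U$ be the set of vertices of $Y$, and let $L$ be a lattice over $U$. The chambers at $[L]$ which lie over $Y$ form an $(r+1)$-thick family of flags in $\pi^{-1}L/L$. By Lemma \ref{lem:affine} this family has at least $N_n(r)$ points off any hyperplane. Lemma \ref{lem:flow} now gives $|U|\geq q^{-C_0}|X(0)|$. Since $|U|\leq n|Z|$ and $|X(n-1)|\leq q^{O(1)}|X(0)|$, the set $Z$ is not small.
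\end{proof}

\begin{remark}\label{rem:spectral}
Lemmas \ref{lem:base} and \ref{lem:reduction}, with $r$ a large constant multiple of $\sqrt q$, prove \eqref{eq:spectral} for every $q$.
\end{remark}

\section{Proof of Theorem \ref{thm:prime}}

In this section $q=p$ and $\K$ is an algebraic closure of $\F_p$. Let $P$ be a set of points of $V$, and fix a non-zero vector in each. For a linear map $T=(T_0,\ldots,T_a):V\otimes\K\to\K^{a+1}$, consider the space of functions $x\mapsto f(Tx)$ on $P$, where $f$ ranges over the forms of degree $D$. Let $\eta_a(P,D)$ be the largest dimension of this space as $T$ varies. The maximum is attained on a non-empty Zariski open set of maps $T$, and $\eta_a(P,D)\leq|P|$. If $T_0$ does not vanish on $P$, then the dimension in question is $h_Q(D)$, where
\begin{equation}\label{eq:chart}
Q=\{(T_1x/T_0x,\ldots,T_ax/T_0x):x\in P\}.
\end{equation}

We call $P$ \emph{$(a,E)$-spread} if $\eta_a(P,E)=\binom{E+a}{a}$. This means that for some $T$ no non-zero form of degree $E$ vanishes on $TP$. By Lemma \ref{lem:base}, the point set of an $r$-thick family in $\F_p^{n+1}$ is $(n,E)$-spread for every $E<r$.

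\begin{lemma}\label{lem:step}
Let $a,D,r,M$ be as in Proposition \ref{prop:inc}. Let $\Omega$ be $r$-thick, and suppose that $P(\Omega_x)$ is $(a,2M)$-spread for every $x\in P(\Omega)$. Then
\[ \eta_{a+1}(P(\Omega),D)\geq\frac{(D+1)^{a+1}}{(a+1)!\,2^aM}. \]
\end{lemma}

\begin{proof}
Put $P=P(\Omega)$. Given $T=(T_0,\ldots,T_{a+1})$ and $x\in P$, define a linear map on $V/x$ by
\[ T^xv=\big((T_0x)(T_iv)-(T_ix)(T_0v)\big)_{1\leq i\leq a+1}. \]
We choose $T$ so that $T_0$ does not vanish on $P$, the function $T_1/T_0$ is injective on $P$, and for each $x\in P$ no non-zero form of degree $2M$ vanishes on $T^xP(\Omega_x)$. These are finitely many Zariski open conditions, so it is enough that each can be met separately. This is clear for the first two. For the last, take $T_0x=1$ and let $(T_1,\ldots,T_{a+1})$ be a map on $V/x$ which witnesses that $P(\Omega_x)$ is spread.

Let $Q\subset\K^{a+1}$ be the image of $P$ as in \eqref{eq:chart}. Each $V_2$ occurring in $\Omega$ maps to a line which contains at least $r$ points of $Q$, with distinct first coordinates. If $V_2$ is spanned by $x\in P$ and $v$, then this line has direction $T^xv$. So no non-zero polynomial of degree at most $2M$ vanishes on the slopes of the lines through the image of $x$. Proposition \ref{prop:inc} now applies, and $\binom{D+a+1}{a+1}\geq(D+1)^{a+1}/(a+1)!$.
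\end{proof}

A single application of this lemma gives our first bound.

\begin{corollary}\label{cor:onestep}
If $n\geq2$ and $5\leq r<\sqrt p$, then $N_n(r)\gg r^{2n-1}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:step} with $a=n-1$, $M=\lfloor(r-1)/2\rfloor$ and $D=\lfloor rM/4\rfloor$. Its hypothesis holds by Lemma \ref{lem:base}.
\end{proof}

The conclusion of Lemma \ref{lem:step} falls short of $(a+1,D)$-spreadness by a factor of about $M$. We can recover spreadness by giving up a few dimensions and part of the degree.

\begin{lemma}\label{lem:recover}
Let $1\leq b\leq m$ and $E\geq 1$. If $P$ is not $(b,E)$-spread, then for every $D$
\[ \eta_m(P,D)\leq2^m(D+1)^{b-1}E^{m-b+1}. \]
\end{lemma}

\begin{proof}
Choose $T$ attaining $\eta_m(P,D)$ such that $T_0$ does not vanish on $P$, and let $Q\subset\K^m$ be as in \eqref{eq:chart}. Fix a graded monomial order. Then $h_Q(D)$ is the number of monomials of degree at most $D$ which are not leading monomials of polynomials vanishing on $Q$.

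Since $P$ is not $(b,E)$-spread, any $b$ of the $m$ coordinates satisfy a non-zero polynomial relation of degree at most $E$ on $Q$. Its leading monomial divides every monomial in which those $b$ variables all have exponent at least $E$. So each monomial that we are counting has at most $b-1$ exponents which are at least $E$. There are at most $\binom{m}{b-1}(D+1)^{b-1}E^{m-b+1}$ of these.
\end{proof}

\begin{proposition}\label{prop:iterate}
Put $K_n=4^nn!$. Let $\rho,k\geq2$ be integers such that $a:=n-\binom{k-1}{2}\geq1$ and $2K_n\rho^{k+1}<p$. If $\Omega$ is an $r$-thick family in $\F_p^{n+1}$ with $r\geq8K_n\rho^2$, then $P(\Omega)$ is $(a,2\rho^k)$-spread. In particular
\[ N_n(r)\geq\rho^{ka}/n!. \]
\end{proposition}

\begin{proof}
We induct on $k$, for all $n$ at once. The case $k=2$ is Lemma \ref{lem:base}. Assume the result for $k$, and suppose that the hypotheses hold for $n$ and $k+1$. Set
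\[ m=n-\binom{k-1}{2},\qquad b=n-\binom k2=m-k+1, \]
\[ M=\rho^k,\qquad E=2\rho^{k+1},\qquad D=2K_n\rho^{k+2}. \]
Then $b\geq1$, $m\geq2$, $M<D<p$ and $D\leq rM/4$. We must show that $P(\Omega)$ is $(b,E)$-spread.

Each $\Omega_x$ is $r$-thick in a space of dimension $n$, so by induction $P(\Omega_x)$ is $(m-1,2M)$-spread. If $P(\Omega)$ were not $(b,E)$-spread, Lemmas \ref{lem:step} and \ref{lem:recover} would give
\[ \frac{(D+1)^m}{m!\,2^{m-1}M}\leq\eta_m(P(\Omega),D)\leq2^m(D+1)^{m-k}E^k. \]
Hence $(D/E)^k<4^mm!\,M\leq K_n\rho^k$. This is false, since $D/E=K_n\rho$.

The last assertion follows because an $(a,2\rho^k)$-spread set has at least $\binom{2\rho^k+a}{a}$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
As $e(Z)\leq(p+1)|Z|$ always, we may assume that $p$ is large in terms of $n$. By Lemma \ref{lem:reduction} it suffices to find $r\ll p^{\theta_n}$ with $N_n(r)\geq2p^{n/2}$.

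First take $r=\lceil C_1p^{n/(4n-2)}\rceil$ with $C_1=C_1(n)$ large. Since $n/(4n-2)\leq1/3$, we have $r<\sqrt p$. Corollary \ref{cor:onestep} then gives $N_n(r)\geq2p^{n/2}$.

For the second exponent put
\[ \ell=\lfloor\sqrt n\rfloor,\qquad k=\ell+1,\qquad a=n-\binom\ell2,\qquad \gamma=\frac{n}{2ka}. \]
Then $k>\sqrt n$ and $a>n/2$, so $\gamma<1/\sqrt n$. Moreover
\[ 2ka-(k+1)n=\ell(n-\ell^2+1)>0, \]
so $(k+1)\gamma<1$. Let $\rho=\lceil2\,n!\,p^{\gamma}\rceil$ and $r=8K_n\rho^2\ll p^{2/\sqrt n}$. For large $p$ we have $2K_n\rho^{k+1}<p$, and Proposition \ref{prop:iterate} gives $N_n(r)\geq\rho^{ka}/n!\geq2p^{n/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:triangles}]
Let $Z$ be the set of edges inside $U$. When $n=2$ every edge joins lattices $L\subset L'$ of index $p$, so \eqref{eq:mixing} with $j=1$ gives $|Z|\ll p|U|$ for small $U$. After increasing the constant $C$ for vertex sets, we may assume that $Z$ is small. The number of triangles is then $e(Z)\ll p^{1/3}|Z|\ll p^{4/3}|U|$.
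\end{proof}

\section{General residue fields}

The degrees in Proposition \ref{prop:inc} are limited by the characteristic, which may be far smaller than $\sqrt q$. For general $q$ we rely instead on the following structural version of the Bourgain-Katz-Tao theorem, due to Lewko \cite[Appendix]{LewkoRes}.

\begin{theorem}\label{thm:BKT}
There is an absolute constant $C$ with the following property. Let $K\geq1$, and suppose that a set $P$ of $N$ points and a set of $N$ lines in $\F_q^2$ have at least $N^{3/2}/K$ incidences. Then there are subfields $G_1,G_2\subseteq\F_q$ with $|G_i|\leq CK^CN^{1/2}$, sets $S_i=a_i+b_iG_i$, and a projective transformation which maps at least $N/(CK^C)$ points of $P$ into $S_1\times S_2$.
\end{theorem}

In particular, under these hypotheses $\F_q$ has a subfield whose order lies between $C^{-2}K^{-2C}N^{1/2}$ and $CK^CN^{1/2}$.

\begin{lemma}\label{lem:plane}
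There is an absolute constant $\epsilon>0$ such that $N_2(r)\geq q^{1+\epsilon}$ whenever $q$ is a sufficiently large non-square and $r\geq q^{1/2-\epsilon}$.
\end{lemma}

\begin{proof}
Suppose that some $r$-thick family has fewer than $q^{1+\epsilon}$ points. By Lemma \ref{lem:affine} we may pass to an $(r-1)$-thick family whose points lie in the affine plane $\F_q^2$. Each of its lines contains $\gg r^2$ pairs of its points, so it has $\ll q^{1+4\epsilon}$ lines. It has $\gg r^2$ points by Lemma \ref{lem:base}, and hence $\gg q^{3/2-3\epsilon}$ incidences.

Add points and lines arbitrarily until there are $N\asymp q^{1+4\epsilon}$ of each. Theorem \ref{thm:BKT} applies with $K\ll q^{9\epsilon}$. If $\epsilon$ is small and $q$ is large, it yields a subfield of order strictly between $q^{1/3}$ and $q$. Such a subfield has order $q^{1/2}$, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(i)]
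We first note that
\[ N_n(r)\geq rN_{n-1}(r-1)\qquad(r\geq2). \]
To see this, fix a subspace $V_{n-1}$ occurring in an $r$-thick family. It lies in at least $r$ of the hyperplanes $V_n$ which occur. By Lemma \ref{lem:affine}, each of these contains at least $N_{n-1}(r-1)$ points of the family off $V_{n-1}$, and these sets of points are disjoint.

We may assume that $q$ is large in terms of $n$. Let $r=\lceil q^{1/2-\epsilon/n}\rceil$. Iterating the inequality above and applying Lemma \ref{lem:plane}, we get
\[ N_n(r)\gg r^{n-2}N_2(r-n+2)\geq q^{(n-2)(1/2-\epsilon/n)+1+\epsilon}=q^{n/2+2\epsilon/n}. \]
Thus $N_n(r)\geq2q^{n/2}$, and Lemma \ref{lem:reduction} gives the result with $c=\epsilon$.
\end{proof}

\appendix
\setcounter{secnumdepth}{0}
\section{Appendix: Dense Subcomplexes when $q$ is a Square}

Here we prove Theorem \ref{thm:general}(ii) by applying the closed orbit method of Kamber and Kaufman \cite{KK} to the complexes of \cite{LSV2}. Let $d=n+1$, which is an odd prime, and let $\phi$ generate $\operatorname{Gal}(\F_{q^d}/\F_q)$. Put $R=\F_q[y,1/y,1/(1+y)]$ and
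\[ \mathcal A=\bigoplus_{j=0}^{d-1}(\F_{q^d}\otimes_{\F_q} R)z^j,\qquad z\xi=\phi(\xi)z\quad(\xi\in\F_{q^d}),\qquad z^d=1+y. \]
Let $\Lambda=\mathcal A^\times/R^\times$. We use the following facts from \cite{LSV1} and \cite{LSV2}; see also \cite[Section 2.3]{Lub}.
\begin{enumerate}
\item[(a)] The algebra $\mathcal A$ splits over $F=\F_q((y))$, and a splitting realizes $\Lambda$ as a cocompact lattice in $\PGL_d(F)$.
\item[(b)] If $g\in\F_q[y]$ is irreducible of degree $m>1$, then reduction modulo $g$ gives a homomorphism $\Lambda\to\PGL_d(\F_{q^m})$ whose image contains $\PSL_d(\F_{q^m})$.
\item[(c)] If $\Lambda(g)$ is the kernel of this map, then $X_g=\Lambda(g)\backslash\B$ is Ramanujan.
\end{enumerate}
Only finitely many conjugacy classes of $\Lambda$ move some vertex a distance at most $2$, and a non-identity element lies in only finitely many of the normal subgroups $\Lambda(g)$. So for large $m$ the quotient $X_g$ satisfies our standing assumption. By (a) and (b),
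\begin{equation}\label{eq:size}
|X_g(0)|\gg_{n,q}q^{m(d^2-1)}.
\end{equation}

Now let $q=q_0^2$. Since $d$ is odd, $\F_{q^d}=\F_{q_0^d}\otimes_{\F_{q_0}}\F_q$, and $\phi$ restricts to a generator of $\operatorname{Gal}(\F_{q_0^d}/\F_{q_0})$. Hence $\mathcal A=\mathcal A_0\otimes_{\F_{q_0}}\F_q$, where $\mathcal A_0$ is given by the same construction over $\F_{q_0}$. Let $\Lambda_0\leq\Lambda$ be the corresponding group, and choose the splitting in (a) to extend one of $\mathcal A_0$. Extension of scalars embeds the building $\B_0$ of $\PGL_d(\F_{q_0}((y)))$ in $\B$. By (a) applied over $\F_{q_0}$, the group $\Lambda_0$ has finitely many orbits on the faces of $\B_0$.

Let $g\in\F_{q_0}[y]$ be irreducible of large odd degree $m$, so that it remains irreducible over $\F_q$. Let $Y$ be the image of $\B_0$ in $X_g$, and let $Z$ be the set of panels of $Y$. The reduction of $\Lambda_0$ modulo $g$ lies in a copy of $\PGL_d(\F_{q_0^m})$. Together with \eqref{eq:size} this gives
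\[ |Z|\ll_{n,q}[\Lambda_0:\Lambda_0\cap\Lambda(g)]\leq q_0^{m(d^2-1)}\ll_{n,q}|X_g(0)|^{1/2}. \]
Every panel of $\B_0$ lies in $q_0+1$ chambers of $\B_0$, and these have distinct images in $X_g$. Since each chamber has $n+1$ panels,
\[ e(Z)\geq\frac{\sqrt q+1}{n+1}\,|Z|. \]
This proves Theorem \ref{thm:general}(ii). When $n=2$, each vertex of $Y$ lies in at least $(q_0^2+q_0+1)(q_0+1)>q^{3/2}$ triangles of $Y$, which justifies the statement following Corollary \ref{cor:triangles}.

\end{document}
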